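# Irreducible representations of general linear groups over finite quotient rings, uniformly in the rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $O$ be the integer ring of a non-archimedean local field of any characteristic, with residue field of $q$ elements. We show that a twist of any irreducible representation of $GL_n(O)$ occurs in a Weil representation determined by its restriction to an abelian unipotent subgroup. This gives a parametrization of all irreducible representations of degree less than $q^{\lfloor n^2/4\rfloor}/4$, and a recursion from rank $n$ to rank $n/2$ for the others. We deduce the Liebeck–Shalev theorem for $GL_n$ over local rings: for every $s>1$, the normalized representation zeta function of $GL_n(O/\mathfrak p^r)$ tends to $1$ as $q^n\to\infty$, uniformly in $O$ and $r$. The threshold $1$ is best possible. Applications are given to commutators, to $SL_n(O)$ and to $SL_n(\mathbb Z)$.

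## 1 Introduction

Let $F$ be a non-archimedean local field, $O$ its integer ring, and $\mathfrak p=\varpi O$ the maximal ideal. The residue field has $q$ elements and characteristic $p$. We impose no condition on $p$ or on the characteristic of $F$. Put $O_r=O/\mathfrak p^r$.

We study how many irreducible representations of each degree the group $GL_n(O_r)$ has. For a group $\mathcal G$, this is measured by
$$\zeta_{\mathcal G}(s)=\sum_{\rho\in\mathrm{Irr}(\mathcal G)}(\dim\rho)^{-s}.$$

For $r=1$ the answer is uniform in all parameters. Liebeck and Shalev [LS] proved that, for $s>1$, $\zeta_{\mathcal G}(s)$ tends to $1$ when $\mathcal G$ runs through finite quasisimple groups of growing order. The representations of small degree of $GL_n(\mathbb F_q)$ are described through Weil representations by Gurevich–Howe [GH] and by Guralnick–Larsen–Tiep [GLT].

For $r>1$, the regular representations are constructed by Stasinski–Stevens [SS] and, for classical groups, by Takase [T]. These have very large degree. The remaining representations have mostly been counted with the group fixed, through the abscissa of convergence $\alpha$ of $\zeta_{SL_n(O)}$.

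- In characteristic zero, Larsen and Lubotzky [LL] proved $\alpha\ge 1/15$. Aizenbud and Avni [AA] proved the first upper bound independent of $n$, namely $22$, and Budur [B] lowered it to $2$. Both upper bounds come from rational singularities. They give no control of $\zeta$ itself as $n$ grows.
- In positive characteristic, these upper bounds are available when $p$ is large compared with $n$ [AA]. The cases $n=2,3$ are studied in [HäS], [HS] and [OPS].

Our main result, Theorem 2.3.1, is the Liebeck–Shalev theorem for $GL_n(O_r)$, uniform in $n$, $r$ and $O$, with the optimal threshold $s>1$. It has the following consequences.

- A product of two commutators is equidistributed in $SL_n(O_r)$, with an error independent of $r$ (Corollary 2.3.4).
- We have $\alpha\le1$ whenever the characteristic of $F$ does not divide $n$, and $\alpha\le 1+O(n^{-2})$ in all cases (Theorem 6.1.1).
- If $n$ is large in terms of $\varepsilon$, then for **every** $N$ the groups $SL_n(O)$ and $SL_n(\mathbb Z)$ have at most $N^{1+\varepsilon}$ irreducible representations of degree at most $N$ (Theorem 6.2.1).

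The proof uses neither the orbit method nor algebraic geometry. We attach to a representation the largest elementary divisor type among the characters of a corner subgroup. This refines Howe's rank [H]. The key step, Theorem 2.3.2, places a twist of the representation in the Weil representation belonging to this type. Over a field, this is the comparison of $U$-rank with tensor rank, or level, in [GH] and [GLT], and Theorem 2.3.3 extends their correspondence. The eigenspace of the extremal character is a representation of a group of Shalika type, whose rank is half as large. This gives the recursion.

We treat only type $A$. We do not determine $\alpha$ for individual $n$; the optimality of the threshold $1$ is shown by $n=2$.

**Notations.** Throughout, $n\ge2$, $G=GL_n(O)$, and
$$m=\lfloor n/2\rfloor,\qquad m'=n-m,\qquad M=mm'=\lfloor n^2/4\rfloor,\qquad i^*=n+1-i .$$
Put $E=F/O$ and $\varphi_r=|O_r^\times|$, with the conventions $\varphi_0=1$ and $1+\mathfrak p^0=O^\times$. Put $\kappa=\prod_{i\ge1}(1-2^{-i})^{-1}$, so that $\kappa^2<12$.

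Representations of compact groups are continuous, finite dimensional and unitary. A *twist* of $\rho$ is $\rho\chi=\rho\otimes(\chi\circ\det)$, where $\chi$ is a character of $O^\times$. For a closed subgroup $H\subset G$, we write $H^1=H\cap SL_n(O)$, and $e_H$ is the projection onto the $H$-fixed vectors. For a set $S$ of indices, $G_S\subset G$ is the general linear group on $S$, and $G_S(c)$ is its principal congruence subgroup of level $\mathfrak p^c$.

## 2 Main results

### 2.1 Type of a representation

Fix a character $\psi$ of $F$ which is trivial on $O$ but not on $\mathfrak p^{-1}$. For disjoint sets of indices $S,S'$, put
$$U_{S,S'}(c)=\{1+X\mid X\in M_{S\times S'}(\mathfrak p^c)\},\qquad U_{S,S'}=U_{S,S'}(0).$$
The characters of $U_{S,S'}$ are
$$\psi_\xi(1+X)=\psi\Bigl(\sum\xi_{ij}X_{ij}\Bigr),\qquad \xi\in M_{S\times S'}(E).$$
We say that $\xi$ has *type* $(a_1\ge a_2\ge\cdots)$ if its columns, or equivalently its rows, span a module isomorphic to $\bigoplus O_{a_i}$. Passing to a submatrix does not increase any $a_i$.

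The *type* $a=(a_1,\dots,a_m)$ of $\rho\in\mathrm{Irr}(G)$ is the lexicographically largest type of a character of $U_{\{1,\dots,m\},\{1^*,\dots,m^*\}}$ which occurs in $\rho$. It is invariant under twists. It is zero exactly when $\rho=\chi\circ\det$.

### 2.2 Weil representations

For a finite $O$-module $T$, let $\omega_T$ be the permutation representation of $G\times\mathrm{Aut}\,T$ on $\mathrm{Hom}(T,E^n)$. This is the Weil representation of the dual pair $(G,\mathrm{Aut}\,T)$. Let $\omega_T^\circ$ be the summand supported on the injective maps.

We will use two standard facts about a finite $O$-module $A$.

1. If $A$ is generated by $d$ elements, then $GL_d(O)$ is transitive on the surjections $O^d\to A$ and on the injections $A\to E^d$. Each of these sets has between $\kappa^{-1}|A|^d$ and $|A|^d$ elements.
2. Put $k_j=\dim\mathfrak p^{j-1}A/\mathfrak p^jA$, and let $t$ be the number of distinct non-zero $k_j$. Then
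$$|A|=\prod_jq^{k_j},\qquad \kappa^{-t}\prod_jq^{k_j^2}\le|\mathrm{Aut}\,A|\le\prod_jq^{k_j^2}.\tag{2.2.1}$$

### 2.3 Main theorems

**Theorem 2.3.1.** *For every $s>1$ there is a constant $C(s)$ such that, for all $O$, all $n\ge2$ and all $r\ge1$,*
$$1\le\frac{\zeta_{GL_n(O_r)}(s)}{|O_r^\times|}\le1+C(s)\left(q^{1-s(n-1)}+q^{-(s-1)\lfloor n^2/4\rfloor}\right).$$

**Theorem 2.3.2.** *Let $\rho\in\mathrm{Irr}(G)$ have type $a$. Then a twist of $\rho$ occurs in $\omega^\circ_T$, where*
$$T=O_{a_1}\oplus\cdots\oplus O_{a_m}\oplus (O_{a_m})^{m'}.$$

**Theorem 2.3.3.** *Let $T=\bigoplus_{i\le m}O_{a_i}$ with $a_1\ge\dots\ge a_m=0$, and let $\sigma\in\mathrm{Irr}(\mathrm{Aut}\,T)$.*

1. *There is a unique $\eta(T,\sigma)\in\mathrm{Irr}(G)$ of type $a$ such that $\eta(T,\sigma)\otimes\sigma$ occurs in $\omega_T$. It satisfies*
$$\frac1{12}\cdot\frac{|T|^n\dim\sigma}{|\mathrm{Aut}\,T|}\le\dim\eta(T,\sigma)\le\frac{|T|^n\dim\sigma}{|\mathrm{Aut}\,T|}.$$
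2. *The map $(T,\sigma,\chi)\mapsto\eta(T,\sigma)\chi$ is a bijection onto the set of irreducible representations with $a_m=0$. This set contains every irreducible representation of degree less than $q^M/4$.*

**Corollary 2.3.4.** *Let $\mathcal G=GL_n(O_r)$ and $g\in SL_n(O_r)$. The number of solutions of $[x,y][z,w]=g$ in $\mathcal G^4$ is*
$$\frac{|\mathcal G|^4}{|SL_n(O_r)|}\,(1+\delta),\qquad|\delta|\le C(2)\,(q^{3-2n}+q^{-M}).$$

**[Proof]** By Frobenius' formula the number is $|\mathcal G|^3\sum_\rho\mathrm{tr}\,\rho(g)/(\dim\rho)^3$. The characters $\chi\circ\det$ contribute $\varphi_r$ to the sum. The other terms contribute at most $\zeta_{\mathcal G}(2)-\varphi_r$ in absolute value. ∎

**Remark 2.3.5.** Theorem 2.3.1 fails for $s=1$. For each $2\le j\le r$, the group $GL_2(O_r)$ has $\varphi_r(\varphi_j-\varphi_{j-1})/2$ principal series representations of degree $q^{j-1}(q+1)$. So $\zeta_{GL_2(O_r)}(1)/\varphi_r$ is unbounded in $r$.

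For fixed $s$ and large $n$, the error term has the correct order of magnitude. Indeed the $q-1$ representations $\eta(O_1,\sigma)$ have degree less than $2q^{n-1}$.

## 3 Proof of Theorem 2.3.2

Fix $\rho\in\mathrm{Irr}(G)$ of type $a$.

### 3.1 Consequences of maximality

**Proposition 3.1.1.** *Let $S,S'$ be disjoint ordered sets of $i\le m$ indices each, and let the character $\psi_\beta$ of $U_{S,S'}$ occur in $\rho$. Suppose that $\beta$ is upper or lower triangular, with leading block $\mathrm{diag}(\varpi^{-a_1},\dots,\varpi^{-a_{i-1}})$. Then $\beta_{ii}\in\mathfrak p^{-a_i}/O$.*

**[Proof]** After conjugation by a permutation matrix, $\psi_\beta$ extends to a character of the $m\times m$ corner which occurs in $\rho$. Let $a'$ be its type. Then $a'_l\ge a_l$ for $l<i$. By maximality, $a'_l=a_l$ for $l<i$, and $a'_i\le a_i$.

Let $c$ be the length of $O\beta_{ii}$. By triangularity, the span of $\beta$ has length at least $a_1+\dots+a_{i-1}+c$. This length is at most $a'_1+\dots+a'_i$. Hence $c\le a_i$. ∎

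Take $0\le k\le m$. Put $I=\{1,\dots,k\}$ and $I^*=\{1^*,\dots,k^*\}$, and let $J$ be the set of the remaining $n-2k$ indices. Let $\xi$ have entry $\varpi^{-a_i}$ at $(i,i^*)$ for $i\in I$, and zero elsewhere. Define the following subspaces of $\rho$:

- $W$ is the $\psi_\xi$-eigenspace of $U_{I,\,J\cup I^*}$;
- $W'$ is the $\psi_\xi$-eigenspace of $U_{I\cup J,\,I^*}$.

Let $\theta(g)=w\,{}^tg^{-1}w^{-1}$, where $w$ is antidiagonal with entries $1$ in the first $m$ rows and $-1$ in the others. This automorphism acts on the corner by a transposition. So $\rho\circ\theta$ has type $a$, and replacing $\rho$ by $\rho\circ\theta$ interchanges $W$ and $W'$.

For $u=1+Y\in U_{J,I^*}$, the space $uW$ is the eigenspace of $U_{I,J\cup I^*}$ for the matrix which agrees with $\xi$ on $I\times I^*$ and has entries
$$\varpi^{-a_i}Y_{j,i^*}\qquad\text{at }(i,j)\in I\times J.\tag{3.1.1}$$

**Proposition 3.1.2.** *$W$ and $W'$ are non-zero.*

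**[Proof]** By the elementary divisor theorem, the character $\psi_\xi$ of $U_{I,I^*}$ occurs in $\rho$. So some extension of it to $U_{I,J\cup I^*}$ occurs. For $j\in J$, apply Proposition 3.1.1 to the rows $1,\dots,i$ and the columns $1^*,\dots,(i-1)^*,j$. This shows that the $(i,j)$ entry of the extension lies in $\mathfrak p^{-a_i}/O$. By (3.1.1) its eigenspace is a translate of $W$. The assertion for $W'$ follows by applying $\theta$. ∎

From now on assume that $J\ne\emptyset$ and that $a_i\ge1$ for all $i\in I$. Take $b\ge0$ with $b\le a_i$ for all $i\in I$. Let $H$ be the group of those $g\in G$ for which

- the column $i^*$ of $g-1$ is divisible by $\varpi^{a_i}$ for each $i\in I$, and
- the other columns of $g-1$ are divisible by $\varpi^b$.

It is the stabilizer of an injection into $E^n$ of the module
$$T=O_{a_1}\oplus\cdots\oplus O_{a_k}\oplus (O_b)^{n-k}.\tag{3.1.2}$$
So a representation occurs in $\omega_T^\circ$ if and only if it has a non-zero $H$-fixed vector.

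Put $K=H\cap G_{J\cup I^*}$ and $K'=\theta(K)$. Thus $K'\subset G_{I\cup J}$ is defined by the corresponding conditions on rows. The group $K$ preserves $W$, and $K'$ preserves $W'$. We call the pair $(k,b)$ *admissible* if $K^1$ acts trivially on $W$ and $K'^1$ acts trivially on $W'$.

**Proposition 3.1.3.**

1. *If $k<m$, then $(k,a_{k+1})$ is admissible.*
2. *If $n=2m+1$ and $k=m$, then $(m,b)$ is admissible if and only if $U_{I^*,J}(b)$ is trivial on $W$ and $U_{J,I}(b)$ is trivial on $W'$. This holds for $b=a_m$.*

**[Proof]** If $|S|\ge2$, the normal closure in $G_S$ of a root subgroup of level $c$ is $G_S(c)^1$. For $c=0$ this is standard. For $c>0$ it follows from Gaussian elimination, since the conjugate $1+x\left(\begin{smallmatrix}1&-1\\1&-1\end{smallmatrix}\right)$ of an elementary matrix has first pivot $1+x$.

Take $i\le\min(k+1,m)$. Put $J_i=J\cup\{i^*,\dots,k^*\}$, which has at least two elements. Let $W_i\supset W$ be the $\psi_\xi$-eigenspace of $U_{\{1,\dots,i-1\},J\cup I^*}$. It is stable under
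$$G_{J_i}\ltimes U_{\{1^*,\dots,(i-1)^*\},J_i}.$$
Choose $j\ne j'$ in $J_i$. Apply Proposition 3.1.1 to the rows $1,\dots,i-1,j$ and the columns $1^*,\dots,(i-1)^*,j'$. It shows that $U_{j,j'}(a_i)$ is trivial on $W_i$. Taking the normal closure, we see that
$$G_{J_i}(a_i)^1\quad\text{and}\quad U_{\{1^*,\dots,(i-1)^*\},J_i}(a_i)\quad\text{are trivial on }W.\tag{3.1.3}$$

Gaussian elimination, with the unit pivots at the positions $(i^*,i^*)$, shows that $K^1$ is generated by

- the elementary matrices contained in $K$,
- the group $G_J(b)^1$, and
- the diagonal matrices with an entry $u\in1+\mathfrak p^{a_i}$ at $i^*$ and $u^{-1}$ at an index of $J$.

In case 1, all of these are covered by (3.1.3). In case 2, all are covered except $U_{I^*,J}(b)$, which is also covered when $b=a_m$. The statements for $W'$ follow by applying $\theta$. ∎

### 3.2 Construction of a fixed vector

**Proposition 3.2.1.** *Let $(k,b)$ be admissible, and assume that $b\ge1$ or $q^{|J|}\ge3$. Then a twist of $\rho$ has a non-zero $H$-fixed vector.*

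**[Proof]** The group $K'$ acts on $W'$ through the determinant. After a twist we may therefore choose a non-zero $w'\in W'$ fixed by $K'$. If $k=0$, then $K'=H$ and we are done. Assume $k\ge1$, and put
$$Q=G_{I\cup J}(b),\qquad R=U_{I^*,I\cup J}(b).$$
Let $N$ be the subgroup of $H$ whose columns in $I\cup J$ are those of the identity matrix.

For $g\in H$, let $g_0$ be obtained by replacing the columns in $I^*$ by those of the identity. Then $g_0\equiv g\pmod{\mathfrak p}$, so $g_0\in RQ$, and $g_0^{-1}g\in N$. Hence $H=RQN$ and $e_H=e_Re_Qe_N$.

*Step 1: $N$ fixes $w'$.* The group $N$ is generated by $N\cap U_{I\cup J,I^*}$, on which $\psi_\xi$ is trivial, and by $N_0=N\cap G_{I^*}$, which preserves $W'$.

The operator $e=e_{U_{I,J}}$ maps $W'$ to $W$. The stabilizer in $U_{I,J}$ of the character defining $W'$ lies in $K'^1$, and the other elements of $U_{I,J}$ move $W'$ to different eigenspaces. So $e$ is injective on $W'$.

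The operator $e$ commutes with $G_J\times G_{I^*}$. Thus $ew'$ is fixed by $G_J(b)$, and hence by $K=K^1G_J(b)$. Since $N_0\subset K$, injectivity shows that $N_0$ fixes $w'$.

*Step 2: averaging over $Q$.* The stabilizer in $Q$ of the character defining $W'$ is $K'$. Therefore
$$v=\sum_{g\in Q/K'}gw'$$
is a sum of non-zero vectors of equal length, lying in the mutually orthogonal spaces $gW'$. It is fixed by $Q$. It is also fixed by $N$, because $Q$ normalizes $N$. It remains to show that $e_Rv\ne0$.

*Step 3: an identity.* Let $P$ be the orthogonal projection onto $W'$. Write an element of $R$ as $r=1+(Z_I,Z_J)$, according to its columns. Call it *good* if $Z_I\in Z_J\,M_{J\times I}(O)$. We claim that
$$Prv_0=Pv_0\qquad\text{for every good $r$ and every $Q$-fixed $v_0$.}\tag{3.2.1}$$

The group $U_{J,I}$ commutes with $P$ and normalizes $Q$. Every good element is conjugate under it to an element $r=1+Z$ of $U_{I^*,J}(b)$. So it is enough to treat such an $r$.

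Take $w\in W'$ and put $w_1=e_{U_{I,J}(b)}w$. By (3.1.1), $w_1$ lies in the sum of the spaces $uW$, where $u=1+Y$ and the column $i^*$ of $Y$ is divisible by $\varpi^{a_i-b}$. For such $u$ we have
$$u^{-1}ru=1+(1-Y)Z(1+Y)\in K^1 .$$
Hence $r$ fixes $w_1$. Since $r$ commutes with $U_{I,J}(b)\subset Q$, we obtain
$$\langle rv_0,w\rangle=\langle rv_0,w_1\rangle=\langle v_0,w_1\rangle=\langle v_0,w\rangle .$$
This proves (3.2.1).

*Step 4: $e_Rv\neq0$.* For $r\in R$, let $\delta(r)$ be the proportion of $g\in Q$ for which $g^{-1}rg$ is not good. If $g^{-1}rg$ is good, then $rv$ and $v$ have the same component in $gW'$, by (3.2.1). The two vectors have the same length, so
$$\mathrm{Re}\langle rv,v\rangle\ge(1-2\delta(r))\,\|v\|^2.\tag{3.2.2}$$

For a primitive column vector $y\in O^{I^*}$, let $R_y$ be the group of the elements $1+\varpi^byz$, where $z=(z_I,z_J)$ is a row vector over $O$. It is normalized by $Q$. Such an element is good if $|z_I|\le|z_J|$ for the maximum norm.

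Suppose $b\ge1$. If $z_J$ is primitive, then $\delta(1+\varpi^byz)=0$, so this element fixes $v$. These elements generate $R$. Hence $e_Rv=v$.

Suppose $b=0$. The proportion of elements of $R_y$ which are not good is at most
$$\frac{q^k-1}{q^{n-k}-1}<q^{-|J|}.$$
Averaging (3.2.2) over $R_y$ and using $q^{|J|}\ge3$, we get
$$\|e_{R_y}v\|^2>(1-2q^{-|J|})\|v\|^2\ge q^{-1}\|v\|^2\qquad\text{for every }y.$$
A non-trivial character of $R$ can be trivial on $R_y$ only when $y$ lies in a fixed proper submodule. This happens for a proportion at most $q^{-1}$ of the primitive $y$. If $e_Rv$ were zero, the average of $\|e_{R_y}v\|^2$ over $y$ would therefore be at most $q^{-1}\|v\|^2$. This is a contradiction. ∎

To prove Theorem 2.3.2, let $k$ be the number of $i$ with $a_i>a_m$, and put $b=a_m=a_{k+1}$. Then $|J|\ge2$, and Propositions 3.1.3 and 3.2.1 apply. ∎

### 3.3 A refinement for odd $n$

We define an integer $b=b(\rho)\le a_m$.

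- If $n$ is even or $a_m=0$, put $b=a_m$.
- If $n$ is odd and $a_m\ge1$, let $b$ be the least integer for which $(m,b)$ is admissible, subject to $b\ge1$ when $q=2$.

The pair $(a,b)$ is invariant under twists and under $\theta$. By Proposition 3.2.1, a twist of $\rho$ occurs in $\omega_T^\circ$, where
$$T=A\oplus B,\qquad A=\bigoplus_{i\le m}O_{a_i},\qquad B=(O_b)^{m'}.\tag{3.3.1}$$

## 4 Eigenspaces of Weil representations

Fix $a$ and $b\le a_m$, and let $T$ be as in (3.3.1). We use the notation of subsection 3.1 with $k=m$. Put $U=U_{I,J\cup I^*}$ and $L=G_I\times G_{J\cup I^*}$. A superscript $\xi$ denotes the $\psi_\xi$-eigenspace of $U$, and $L_\xi$ is the stabilizer of $\psi_\xi$ in $L$.

We identify $A$ with the image of ${}^t\xi:O^m\to E^{m'}$. The $L$-orbit of ${}^t\xi$ consists of all maps with image isomorphic to $A$. Hence, if $\rho^\xi$ contains a representation $\sigma$ of $L_\xi$, then
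$$\dim\rho\ge\kappa^{-2}\,\frac{|A|^n}{|\mathrm{Aut}\,A|}\,\dim\sigma.\tag{4.0.1}$$

### 4.1 A mixed model

Apply the Fourier transform to the first $m$ coordinates of $\mathrm{Hom}(T,E^n)$. This gives a basis of $\omega_T$ indexed by the pairs
$$y:O^m\to T,\qquad x:T\to E^{m'}.$$
The group $U$ acts on the basis vector $(y,x)$ by the character with matrix ${}^t(xy)$. An element $(g_1,g_2,h)\in L\times\mathrm{Aut}\,T$ sends $(y,x)$ to $(hyg_1^{-1},g_2xh^{-1})$. So $\omega_T^\xi$ is the permutation representation of $L_\xi\times\mathrm{Aut}\,T$ on
$$\Omega=\{(y,x)\mid xy={}^t\xi\}.$$

Take $(y,x)\in\Omega$, and let $x'$ be the composite of $x$ with the projection onto the coordinates in $I^*$. Both $\mathrm{Im}\,y$ and $\mathrm{Im}\,x'$ are subquotients of $T$ with at most $m$ generators, so they have order at most $|A|$. The image of $x'y$ is $A$. Therefore
$$T=\mathrm{Im}\,y\oplus\mathrm{Ker}\,x',\qquad\mathrm{Im}\,y\simeq A,\qquad\mathrm{Ker}\,x'\simeq B.\tag{4.1.1}$$

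Put
$$A^+=A+(\mathfrak p^{-b}/O)^{m'},\qquad\Gamma=\{h\in\mathrm{Aut}\,A^+\mid hA=A\}.$$
The restriction $(g_1,g_2)\mapsto g_2|_{A^+}$ maps $L_\xi$ onto $\Gamma$, by the transitivity recalled in subsection 2.2. If $n$ is even or $b=0$, then $\Gamma=\mathrm{Aut}\,A$. Otherwise
$$\Gamma=(\mathrm{Aut}\,A\times O_b^\times)\ltimes A[\mathfrak p^b],\tag{4.1.2}$$
where the $\mathfrak p^b$-torsion submodule $A[\mathfrak p^b]$ is the image of $U_{I^*,J}$.

**Proposition 4.1.1.** *The group $L_\xi$ acts on $\omega_T^\xi$ through $\Gamma$. If $\rho$ has type $a$ and both $\rho$ and $\rho\chi$ occur in $\omega_T$, then $\chi$ is trivial on $1+\mathfrak p^b$.*

**[Proof]** By (4.1.1), every $(y,x)\in\Omega$ satisfies $\mathrm{Im}\,x\subset A^+$ and $\mathrm{Ker}\,y=\mathrm{Ker}\,{}^t\xi$. Suppose that $(g_1,g_2)\in L_\xi$ and that $g_2$ is trivial on $A^+$. Then $g_2x=x$ and ${}^t\xi g_1={}^t\xi$, so $yg_1=y$. This proves the first assertion.

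The kernel of $L_\xi\to\Gamma$ contains the diagonal matrix with any $u\in1+\mathfrak p^b$ at the index $m+1$ and $1$ elsewhere. This matrix acts trivially on both $\rho^\xi$ and $(\rho\chi)^\xi$. These spaces are non-zero by Proposition 3.1.2, so $\chi(u)=1$. ∎

### 4.2 Counting representations with a given eigenspace

**Proposition 4.2.1.** *Let $\sigma\in\mathrm{Irr}(\Gamma)$. The number of $\rho\in\mathrm{Irr}(G)$ which occur in $\omega_T^\circ$ and satisfy $\sigma\subset\rho^\xi$ is at most $2\kappa^3(b+1)q^{Mb}$.*

**[Proof]** Two points of $\Omega$ lie in the same $L_\xi$-orbit if and only if they have the same pair $(\mathrm{Im}\,y,\mathrm{Ker}\,x)$. By (4.1.1), this pair is conjugate under $\mathrm{Aut}\,T$ to $(A,B_0)$, where $B/B_0$ is cyclic of some length $c\le b$. Here $c=0$ when $n$ is even. The number $c$ determines the conjugacy class. So $L_\xi\times\mathrm{Aut}\,T$ has at most $b+1$ orbits on $\Omega$.

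Let $\Sigma$ be the stabilizer of a point of $\Omega$. Up to conjugacy, its image $\bar\Sigma$ in $\mathrm{Aut}\,T$ is the stabilizer of $(A,B_0)$. This stabilizer contains $\mathrm{Aut}\,A$ and the group $\mathrm{Hom}(B/B_0,A)$, of order $q^{mc}$. It also contains the stabilizer of $B_0$ in $\mathrm{Aut}\,B$, whose index is at most $2q^{mc}$. Hence
$$|\bar\Sigma|\ge\tfrac12|\mathrm{Aut}\,A|\,|\mathrm{Aut}\,B|.$$

Write $\omega_T^\circ=\bigoplus\rho\otimes\Theta(\rho)$. For each $\rho$ to be counted, $\sigma\otimes\Theta(\rho)$ is a non-zero submodule of $\omega^\xi_T$. So it has a non-zero vector fixed by one of at most $b+1$ stabilizers $\Sigma$.

Let $\Sigma$ act on $\omega_T^\circ$ through $\bar\Sigma$. This group permutes the injections freely, so
$$\sum_\rho\dim\rho\cdot\dim(\sigma\otimes\Theta(\rho))^\Sigma=\dim(\sigma\otimes\omega_T^\circ)^\Sigma\le\frac{|T|^n}{|\bar\Sigma|}\dim\sigma .$$
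By (4.0.1), the number of our $\rho$ is therefore at most $2(b+1)\kappa^2|B|^n/|\mathrm{Aut}\,B|$. Finally, $|B|^n/|\mathrm{Aut}\,B|\le\kappa|B|^m=\kappa q^{Mb}$. ∎

### 4.3 Proof of Theorem 2.3.3

Here $b=0$ and $T=A$. By (4.1.1), $\omega_T^\xi$ is the two-sided regular representation $\bigoplus_\sigma\sigma^\vee\otimes\sigma$ of $\mathrm{Aut}\,T$.

The matrix of every character of $U$ in $\omega_T$ factors through $T$. Together with Proposition 3.1.2, this shows that a constituent $\rho$ of $\omega_T$ has type $a$ if and only if $\rho^\xi\ne0$.

Write $\omega_T=\bigoplus\rho\otimes\Theta'(\rho)$. Then
$$\bigoplus_\rho\rho^\xi\otimes\Theta'(\rho)=\bigoplus_\sigma\sigma^\vee\otimes\sigma .$$
The right side is multiplicity free, and in each of its terms either factor determines the other. So each non-zero term on the left equals exactly one term on the right. This defines $\eta(T,\sigma)$, and shows that these are precisely the constituents of $\omega_T$ of type $a$.

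The bijection in assertion 2 now follows from Theorem 2.3.2 and Proposition 4.1.1. The same two results show that $\eta(T,\sigma)\otimes\sigma$ lies in $\omega_T^\circ$. This is a free $\mathbb C[\mathrm{Aut}\,T]$-module, which gives the upper bound for the degree. The lower bound is (4.0.1).

Finally, suppose that $\rho$ has $a_m\ge1$. Then the orbit of $\psi_\xi$ under $G_{J\cup I^*}$ has at least $\kappa^{-1}|A|^{m'}\ge q^M/4$ elements, so $\dim\rho\ge q^M/4$. ∎

## 5 Proof of Theorem 2.3.1

Fix $s>1$. The letter $C$ denotes constants depending only on $s$. For $\rho\in\mathrm{Irr}(G)$ put $S(\rho)=\{\chi\mid\rho\chi\simeq\rho\}$, and define
$$Z_n=\sum_{[\rho]}\frac{(\dim\rho)^{-s}}{|S(\rho)|},\qquad Z_0=Z_1=1,$$
where $[\rho]$ runs over the twist classes. A twist class which meets $\mathrm{Irr}(GL_n(O_r))$ meets it in $\varphi_r/|S(\rho)|$ elements. Hence
$$\varphi_r\le\zeta_{GL_n(O_r)}(s)\le\varphi_rZ_n,\tag{5.0.1}$$
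and the upper bound also holds for $n=0,1$. It is enough to estimate $Z_n$.

### 5.1 Representations of the stabilizer

For finite groups $\Delta\subset\mathcal G$ with index $\iota$, Frobenius reciprocity gives
$$\zeta_{\mathcal G}(s)\le\iota\,\zeta_\Delta(s),\qquad\zeta_\Delta(s)\le\iota^{1+s}\zeta_{\mathcal G}(s).\tag{5.1.1}$$
Indeed, an irreducible representation of either group is incident with at most $\iota$ irreducible representations of the other, and incident representations have degree ratio between $1$ and $\iota$.

Keep the notation of section 4, with $b\ge1$. Put
$$k_j=\#\{i\mid a_i\ge j\}\quad(1\le j\le a_1),\qquad\nu=|A|^m/|\mathrm{Aut}\,A|.$$
Note that $k_j=m$ for $j\le b$.

**Proposition 5.1.1.**

1. *We have $\zeta_{\mathrm{Aut}\,A}(s)\le\nu^{1+s}\varphi_{a_1}Z_m$.*
2. *If $n$ is odd, the sum of $(\dim\sigma)^{-s}$ over those $\sigma\in\mathrm{Irr}(\Gamma)$ which are non-trivial on $A[\mathfrak p]$ is at most*
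$$2\,\nu^{1+s}\varphi_{a_1}Z_{m-1}\prod_{b<j\le a_1}q^{2k_j-1}.$$

**[Proof]** 1) Consider the stabilizer in $GL_m(O_{a_1})$ of the kernel of a surjection $O^m\to A$. It has index at most $\nu$, and it maps onto $\mathrm{Aut}\,A$. Apply (5.1.1) and (5.0.1).

2) Let $D$ be the dual module of $A$, and identify $\mathrm{Aut}\,A$ with $\mathrm{Aut}\,D$. The characters of $A[\mathfrak p^b]$ which are non-trivial on $A[\mathfrak p]$ are the elements $\lambda\in D/\mathfrak p^bD$ not divisible by $\varpi$. There are fewer than $q^{mb}$ of them. Let $\Gamma_\lambda$ and $o(\lambda)$ be the stabilizer and the orbit size of $\lambda$ under $\mathrm{Aut}\,A\times O_b^\times$. By Clifford theory for (4.1.2), our sum is
$$\sum_\lambda o(\lambda)^{-1-s}\zeta_{\Gamma_\lambda}(s).$$

Lift $\lambda$ to $\tilde\lambda\in D$. Choose a surjection $\phi:O^{m-1}\oplus O\to D$ sending the last basis vector to $\tilde\lambda$, and put $D'=\phi(O^{m-1})$. Let $\Delta\subset\Gamma_\lambda$ consist of the automorphisms of $D$ which fix $\tilde\lambda$ and preserve $D'$.

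The quotient $D/D'$ is cyclic, of some length $l\le a_1$. The number of submodules with such a quotient is at most
$$|\mathrm{Hom}(D,O_l)|/\varphi_l\le2\prod_{j\le l}q^{k_j-1}\le2|A|q^{-a_1}.$$
The element $\lambda$ has $|A|q^{-mb}$ lifts. Hence
$$[\Gamma_\lambda:\Delta]\le q^b\cdot|A|q^{-mb}\cdot2|A|q^{-a_1}.$$

Every automorphism of $D'$ lifts to $O^{m-1}$. So $\Delta$ is a quotient of the stabilizer of $\mathrm{Ker}\,\phi$ in $GL_{m-1}(O_{a_1})$. We bound the index of this stabilizer.

Each conjugate of $\mathrm{Ker}\,\phi$ is the kernel of a surjection sending the last basis vector to $\tilde\lambda$. There are at most $|A|^{m-1}$ such surjections. The stabilizer of $\tilde\lambda$ in $\mathrm{Aut}\,D$ acts freely on them and preserves kernels. The orbit of $\tilde\lambda$ has at most $o(\lambda)|A|q^{-mb}$ elements. So the index is at most $\nu\,o(\lambda)q^{-mb}$.

By (5.1.1) and (5.0.1), our sum is at most
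$$q^{mb}\cdot2|A|^2q^{b-mb-a_1}\cdot(\nu q^{-mb})^{1+s}\varphi_{a_1}Z_{m-1}.$$
This equals $q^{-(s-1)mb}$ times the asserted bound. ∎

### 5.2 Induction on the rank

Let $Z(a,b)$ be the contribution to $Z_n$ of the twist classes with invariants $(a,b)$. Put $Z_{n,b}=\sum_aZ(a,b)$.

Let $\rho$ have invariants $(a,b)$. The stabilizer of an injection $T\to E^n$ has determinants in $1+\mathfrak p^b$. With subsection 3.3 and Proposition 4.1.1, this shows that the $\chi$ for which $\rho\chi$ occurs in $\omega_T^\circ$ form one coset of the character group of $O_b^\times$. In particular
$$|S(\rho)|\le\varphi_b,\tag{5.2.1}$$
and $\varphi_bZ(a,b)$ is the sum of $(\dim\rho)^{-s}$ over the $\rho$ with invariants $(a,b)$ which occur in $\omega_T^\circ$.

*The case $b=0$.* We have $Z(0,0)=1$. For $a\ne0$, the group $\Gamma$ has at most $|\mathrm{Aut}\,A|$ irreducible representations. So Proposition 4.2.1, (4.0.1) and (2.2.1) give
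$$Z(a,0)\le C\prod_jq^{f(k_j)},\qquad f(k)=k^2-sk(n-k).$$
Put $\varepsilon_n=q^{1-s(n-1)}+q^{-(s-1)M}$. We have $f(1)=1-s(n-1)$ and $f(m)\le-(s-1)M$. For $1\le k\le m$,
$$f(k)\le\max\{f(1),f(m)\}-2(k-1)(m-k).$$
Hence $\sum_kq^{f(k)}\le C\varepsilon_n$, and each term is at most $2^{1-s}$. Since $\varepsilon_n\le2$, we obtain
$$Z_{n,0}\le1+C\Bigl(\prod_{k=1}^m(1-q^{f(k)})^{-1}-1\Bigr)\le1+C\varepsilon_n.\tag{5.2.2}$$

*The case $b\ge1$.* At the cost of a factor $2$, we may count only those $\rho\subset\omega_T^\circ$ for which $\rho^\xi$ contains one of the representations counted in Proposition 5.1.1. For even $n$ this is no restriction.

For odd $n$, suppose first that $(m,b-1)$ is not admissible. By Proposition 3.1.3, after replacing the twist class by its image under $\theta$ if necessary, $U_{I^*,J}(b-1)$ is non-trivial on $\rho^\xi$. The image of this group in $\Gamma$ is $A[\mathfrak p]$. If instead $(m,b-1)$ is admissible, then $q=2$ and $b=1$. In that case $O_b^\times$ is trivial, and $\Gamma$ acts on $\rho^\xi$ through $\mathrm{Aut}\,A$.

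Put $\bar Z=\max(Z_m,Z_{m-1})$ and $e=m'-m\in\{0,1\}$. The bound (4.0.1) reads $\dim\rho\ge\kappa^{-2}\nu|A|^{m'}\dim\sigma$. With Propositions 4.2.1 and 5.1.1 it gives
$$Z(a,b)\le C\,\bar Z\,(b+1)\,q^{Mb}\,\frac{\varphi_{a_1}}{\varphi_b}\,\nu\,|A|^{-sm'}\prod_{b<j\le a_1}q^{e(2k_j-1)}.$$
Let $t$ be the number of distinct values among the $k_j$ with $b<j\le a_1$. By (2.2.1),
$$Z(a,b)\le C\,\bar Z\,(b+1)\,q^{-(s-1)Mb}\,\kappa^t\prod_{b<j\le a_1}q^{h(k_j)},$$
where
$$h(k)=1+k(m-k)-skm'+e(2k-1).$$
For both values of $e$ we have $h(k)\le-k(k-1)-(s-1)$.

The type $a$ is determined by $b$ and the multiset $\{k_j\mid j>b\}$. Summing the last two factors over all such multisets gives at most
$$\prod_{k\ge1}\Bigl(1+\frac{\kappa x_k}{1-x_k}\Bigr)\le C,\qquad x_k=2^{-k(k-1)-(s-1)}.$$
Therefore
$$Z_{n,b}\le C\,\bar Z\,(b+1)\,q^{-(s-1)Mb}\qquad(b\ge1).\tag{5.2.3}$$

*Conclusion.* Adding (5.2.2) and (5.2.3), we find
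$$Z_n\le1+C\varepsilon_n\max_{i<n}Z_i.$$
Hence $\max_{i\le n}Z_i\le\prod_{i=2}^n(1+C\varepsilon_i)$. This product is bounded independently of $n$ and $q$. Substituting back gives $Z_n\le1+C\varepsilon_n$, and Theorem 2.3.1 follows from (5.0.1). ∎

## 6 Special linear groups

### 6.1 The group $SL_n(O)$

**Theorem 6.1.1.** *Let $s>1$, and let $C$ denote constants depending only on $s$.*

1. *If the characteristic of $F$ does not divide $n$, then $\zeta_{SL_n(O)}(s)$ converges.*
2. *If $p\nmid n$, then $\zeta_{SL_n(O)}(s)\le1+C\bigl(q^{1-s(n-1)}+n^{2+s}q^{-(s-1)M}\bigr)$.*
3. *For every $O$ and every $n\ge3$, the series $\zeta_{SL_n(O)}(s)$ converges if $s>1+3/(M-1)$.*
4. *There is $n_0(s)$ such that $\zeta_{SL_n(O)}(s)\le1+Cq^{1-s(n-1)}$ for every $O$ and every $n\ge n_0(s)$.*

**[Proof]** Each irreducible representation of $SL_n(O)$ lies under exactly one twist class $[\rho]$. Suppose that the restriction of $\rho$ has $t$ distinct constituents, each of multiplicity $\mu$. Then $\mu^2t=|S(\rho)|$. These constituents contribute
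$$t(\mu t)^s(\dim\rho)^{-s}\le|S(\rho)|^{1+s}(\dim\rho)^{-s}.$$
So $\zeta_{SL_n(O)}(s)$ is bounded by the series $Z_n$ with its terms multiplied by $|S(\rho)|^{2+s}$.

Comparing central characters gives $|S(\rho)|\le[O^\times:(O^\times)^n]$. This index is finite in case 1, and at most $n$ in case 2. By (5.2.1), we also have $|S(\rho)|\le q^b$, and in particular $|S(\rho)|=1$ when $b=0$.

Assertions 1 and 2 now follow from (5.2.2) and (5.2.3), in which $\bar Z\le C$. The same estimates give, for every $O$,
$$\zeta_{SL_n(O)}(s)\le1+C\varepsilon_n+C\sum_{b\ge1}(b+1)\,q^{(2+s-(s-1)M)b}.$$
This proves assertions 3 and 4. ∎

### 6.2 The group $SL_n(\mathbb Z)$

For a discrete group, $\zeta$ is formed with all finite dimensional irreducible complex representations.

**Theorem 6.2.1.** *For every $s>1$,*
$$\lim_{n\to\infty}\zeta_{SL_n(\mathbb Z)}(s)=1 .$$
*Moreover there is $n_1(s)$ with the following property. If $n\ge n_1(s)$, then for every $N\ge1$ the group $SL_n(\mathbb Z)$, and every group $SL_n(O)$, has at most $N^s$ irreducible representations of degree at most $N$.*

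**[Proof]** For $n\ge3$, superrigidity and the triviality of the congruence kernel give the Euler product
$$\zeta_{SL_n(\mathbb Z)}(s)=\zeta_{SL_n(\mathbb C)}(s)\prod_p\zeta_{SL_n(\mathbb Z_p)}(s),$$
where the first factor counts rational representations; see [LL]. The product over $p$ tends to $1$ by assertion 4 of Theorem 6.1.1.

By Weyl's formula, the rational irreducible representations are indexed by positive integers $c_1,\dots,c_{n-1}$. By the inequality of arithmetic and geometric means, their degrees satisfy
$$\prod_{i\le j}\frac{c_i+\dots+c_j}{j-i+1}\ \ge\ \prod_lc_l^{v_l},\qquad v_l=\sum_{i\le l\le j}\frac1{j-i+1}.$$
There are $\min(d,l,n-l,n-d)$ intervals of length $d$ containing $l$. So $v_l\ge\max\{\log n,\min(l,n-l)\}$. The first factor is therefore at most $\prod_l\sum_{c\ge1}c^{-sv_l}$, which tends to $1$.

For large $n$, each of the groups in question thus has $\zeta(s)\le3/2$. Its number of irreducible representations of degree at most $N$ is then at most $1+\lfloor N^s/2\rfloor\le N^s$. ∎
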